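\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newtheorem{caveat}[defn]{Caveat}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\slope}{slope}
\renewcommand{\thepart}{\Roman{part}}

\title{General versus very general points in plane interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given $m$ points in the projective plane, let $\alpha_t$ be the least degree of a curve which has multiplicity at least~$t$ at each of them. For fixed~$t$, this number is constant on a dense open set of configurations. Ballico, Cid-Ruiz and Singh asked whether a single dense open set serves all~$t$ at once. We show that the answer is no, over any algebraically closed field of characteristic zero and for every nonsquare $m \geq 80$.

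More precisely, for all large solutions of $(d+1)(d+2) = mt(t+1)$, the configurations with $\alpha_t \leq d$ form a hypersurface, and this hypersurface has an irreducible component whose degree grows at least linearly in~$t$. We detect the component as a corner of a piecewise linear function, obtained by expanding the interpolation determinant in theta series.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Basics}

\section{Introduction}

\subsection*{Multiple points}
Let $p = (p_1,\ldots,p_m)$ be a tuple of distinct points in~$\PP^n$. For $t \geq 1$, we write $\alpha_t(p)$ for the least degree of a hypersurface with multiplicity at least~$t$ at each~$p_i$. This is the initial degree of the $t$-th symbolic power of the ideal of the points. Its study gained prominence through Nagata's work on Hilbert's fourteenth problem~\cite{nagata}.

The existence of such a hypersurface in a given degree is a rank condition on a matrix. Hence $\alpha_t$ attains its maximum on a dense open set $U_t \subseteq (\PP^n)^m$. Statements about all multiplicities at once, such as Nagata's conjecture, are therefore made for \emph{very general} points, meaning points outside a countable union of proper closed subsets. This is a real restriction. Over a countable field, it does not even guarantee that there is a configuration to which the statement applies.

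\subsection*{General points}
One would prefer to speak about \emph{general} points, meaning points in one dense open set. Ballico, Cid-Ruiz and Singh~\cite[Question~1.2]{bcs} ask whether this is possible, and describe the question as completely open:
\begin{quote}
Is there a dense open subset of~$(\PP^n)^m$ on which each of the functions $\alpha_1, \alpha_2, \alpha_3, \ldots$ is constant?
\end{quote}
We prove that \emph{there is no such subset if $n = 2$ and $m \geq 80$ is not a square} (Corollary~\ref{cor:main}).

The multiplicities responsible for this come from Pell's equation. For infinitely many pairs~$(d,t)$, the number of monomials of degree~$d$ equals the number of conditions imposed by $m$ points of multiplicity~$t$. The interpolation problem is then governed by a single determinant~$\Delta_{d,t}$. Two things could still go wrong. The determinant could vanish identically. Or, like a confluent Vandermonde determinant, it could be a product of high powers of a few polynomials which do not depend on~$t$. Theorem~\ref{thm:main} excludes both.

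\subsection*{Theta series and lattice points}
We expand $\Delta_{d,t}$ along a plane cubic parametrized by theta series. This gives a valuation of~$\Delta_{d,t}$ for each real number~$\lambda$. The expected initial form is the interpolation determinant of the monomials in a certain triangle, whose shape depends on~$\lambda$.

In Part~\ref{part:lattice}, we show that this monomial determinant is nonzero for all irrational~$\lambda$ in a short interval around~$\sqrt{m}/6$. There is no slack in the dimension count, so the rounding errors along the sides of the triangle have to be cancelled exactly. In Part~\ref{part:theta}, we let $\lambda$ vary. When a lattice point crosses a side of the triangle, the valuation, as a function of~$\lambda$, has a corner. Some irreducible factor of~$\Delta_{d,t}$ must share this corner, and a corner at a rational number with large denominator forces the factor to have large degree.

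\subsection*{Limitations}
Our argument needs characteristic zero. It does not decide the question for $m < 80$, for square~$m$, or for~$n \geq 3$. We comment on these cases in Section~\ref{sect:outlook}.

\subsection*{Introductory literature}
Apart from basic algebra, we only use the solvability of Pell's equation and elementary facts about continued fractions, which can be found in~\cite{hw}. Tevelev's notes~\cite{tevelev} give the geometric picture behind the theta series.

\subsection*{Related work}
Ballico, Cid-Ruiz and Singh approach their question through generic freeness of the local cohomology of a Rees algebra. They prove this generic freeness for $m \leq n+2$, where the answer is affirmative, and they disprove it for nine points in the plane, using torsion points on cubics~\cite{bcs}. Their example does not affect~$\alpha_t$: for nine points on a smooth cubic, B\'ezout's theorem gives $\alpha_t = 3t$. The need to work around the question also arises in Malara's study of containment problems~\cite[Section~3.2]{malara}. A related phenomenon was found by Lesieutre~\cite{lesieutre}, who constructed a real divisor class on the blow-up of the plane in ten points whose nefness is not an open condition.

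The degeneration we use is due to OpenAI's proof of Nagata's conjecture~\cite{openai:nagata}. That proof passes to the normal bundle of a cubic, lets theta functions tend to monomials, and counts the lattice points of a polygon line by line. The version with a triangle is explained by Tevelev~\cite{tevelev}, and a tropical version by Bruce~\cite{bruce}. Compression of lattice slices appears in the companion paper~\cite{openai:seshadri}. Cutting monomial diagrams is Dumnicki's method~\cite{dumnicki}. The first half of the proof of Proposition~\ref{prop:absorb} is a monomial form of the differential Horace lemma of Alexander and Hirschowitz~\cite{ah}. We prove all of these tools in the form in which we need them.

The nonvanishing of $\Delta_{d,t}$ is an instance of the Segre--Harbourne--Gimigliano--Hirschowitz conjecture. It does not follow from Nagata's inequality $\alpha_t > t\sqrt{m}$, since $d - t\sqrt{m}$ tends to $(\sqrt{m}-3)/2 > 0$. For equal multiplicities, that conjecture was proved for square~$m$ by Evain~\cite{evain} and for $t \leq 42$ by Dumnicki~\cite{dumnicki}. Individual cases related to Pell's equation were treated by Ciliberto and Miranda~\cite{cm} and by Petrakiev~\cite{petrakiev}; see also~\cite[Section~3]{few}. For our purposes nonvanishing alone would not suffice, as we need to know a whole range of initial forms.

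\subsection*{Notational conventions}
Throughout, $\kk$ is an algebraically closed field of characteristic zero and $\NN = \{0,1,\ldots\}$. We put $z_+ = \max\{z,0\}$ and $\tau_j = j(j+1)/2$. The letter~$t$ always denotes the multiplicity, and $\tau = \tau_t$ is the number of conditions imposed by one point.

\section{The interpolation determinant}

\subsection{Pell pairs}

\begin{defn}
A \emph{Pell pair} for~$m$ is a pair $(d,t)$ of positive integers such that $(d+1)(d+2) = mt(t+1)$, or equivalently
\begin{equation}\label{eq:pell}
  (2d+3)^2 - m(2t+1)^2 = 1-m.
\end{equation}
\end{defn}

\begin{lemma}
If $m$ is not a square, there are infinitely many Pell pairs for~$m$.
\end{lemma}

\begin{proof}
Choose positive integers with $a^2 - mb^2 = 1$. The square $\epsilon$ of $a + b\sqrt{m}$ has norm~$1$ and is congruent to~$1$ modulo $2\ZZ[\sqrt{m}]$. The numbers $(1+\sqrt{m})\epsilon^j$ thus have norm $1-m$, and their two coordinates are odd and tend to infinity.
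\end{proof}

\subsection{Jet determinants}

\begin{defn}
Let $f_1,\ldots,f_{n\tau}$ be functions of two variables and let $\delta_1,\delta_2$ be commuting derivations. Their \emph{jet determinant} is the determinant of the matrix with entries $(\delta_1^\alpha\delta_2^\beta f_l)(p_i)$. Here $p_1,\ldots,p_n$ are independent copies of the pair of variables, the columns are indexed by~$l$, and the rows by the triples $(i,\alpha,\beta)$ with $\alpha + \beta < t$.

For a Pell pair $(d,t)$, the \emph{interpolation determinant}
\[ \Delta_{d,t} \in \kk[u_1,v_1,\ldots,u_m,v_m] \]
is the jet determinant of the monomials of degree at most~$d$ in $u$ and~$v$, with respect to $\partial_u$ and~$\partial_v$.
\end{defn}

For a tuple $p$ of distinct points in the affine plane, $\Delta_{d,t}(p) = 0$ if and only if $\alpha_t(p) \leq d$.

\begin{thm}\label{thm:main}
Let $m \geq 80$ be a nonsquare. There is a constant $c > 0$ such that, for all but finitely many Pell pairs~$(d,t)$, the polynomial $\Delta_{d,t}$ is nonzero and has an irreducible factor of total degree at least~$ct$.
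\end{thm}

The proof is completed in Section~\ref{sect:factors}. We first record how the theorem answers the question from the introduction.

\begin{cor}\label{cor:main}
Let $m \geq 80$ be a nonsquare. Let $U \subseteq (\PP^2)^m$ be any dense open set of tuples of distinct points. Then $\alpha_t$ is nonconstant on~$U$ for infinitely many~$t$. More precisely, for all but finitely many Pell pairs~$(d,t)$, the set $U$ contains a tuple with $\alpha_t = d+1$ and a tuple with $\alpha_t \leq d$.
\end{cor}

\begin{proof}
Choose a nonzero polynomial $P \in \kk[u_1,\ldots,v_m]$ whose nonvanishing locus is contained in~$U$. Let $(d,t)$ be as in the theorem, with $ct > \deg P$. At a tuple where $P\Delta_{d,t}$ does not vanish, we have $\alpha_t > d$, and $\alpha_t \leq d+1$ by counting conditions. The large irreducible factor of~$\Delta_{d,t}$ does not divide~$P$. It therefore has a zero in~$U$, and there $\alpha_t \leq d$.
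\end{proof}

We will repeatedly change coordinates in jet determinants.

\begin{lemma}\label{lemma:chain}
Let $R$ be a commutative ring with commuting derivations $\delta_1,\delta_2$, and let $u,v,g \in R$. Put $J = \delta_1(u)\delta_2(v) - \delta_2(u)\delta_1(v)$ and $e = \tau_0 + \cdots + \tau_{t-1}$. There is a matrix $T$ over~$R$ of determinant $g^\tau J^e$ such that
\[ \bigl(\delta_1^\alpha\delta_2^\beta(g f(u,v))\bigr)_{\alpha+\beta<t}
  = T \cdot \bigl((\partial_1^\alpha\partial_2^\beta f)(u,v)\bigr)_{\alpha+\beta<t} \]
for all polynomials $f$ whose coefficients are killed by $\delta_1$ and~$\delta_2$. If $u$ and $v$ are invertible, the same holds for Laurent polynomials.
\end{lemma}

\begin{proof}
The product rule and the chain rule yield a matrix $T$ which is block triangular with respect to the order $j = \alpha+\beta$. Its $j$-th diagonal block is $g$ times the $j$-th symmetric power of the Jacobian matrix, and so has determinant $g^{j+1}J^{\tau_j}$.
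\end{proof}

\part{Lattice points}\label{part:lattice}

\section{Poised sets}

We now consider interpolation by spaces spanned by monomials. The multiplicity $t$ is fixed.

\begin{defn}
Let $S \subset \ZZ^2$ be a set of $n\tau$ points. Let
\[ D_S = \det\bigl(a^\alpha b^\beta x_i^a y_i^b\bigr)_{(i,\alpha,\beta),\,(a,b) \in S} \]
be the jet determinant of the monomials $x^ay^b$ with $(a,b) \in S$, with respect to $x\partial_x$ and~$y\partial_y$. The set $S$ is \emph{poised} if $D_S \neq 0$.
\end{defn}

Equivalently, there are $n$ points in the torus such that no nonzero Laurent polynomial supported in~$S$ vanishes to order~$t$ at all of them. Poisedness is therefore invariant under translations and under~$\mathrm{GL}_2(\ZZ)$.

The \emph{rows} of $S$ are its intersections with horizontal lines. A finitely supported sequence $\ell = (\ell_0,\ell_1,\ldots)$ of natural numbers has the \emph{diagram}
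\[ [\ell] = \{ (a,b) \in \NN^2 \mid a < \ell_b \}. \]
We call $\ell$ poised if its diagram is. The basic example is the sequence
\[ \kappa^1 = (t,t-1,\ldots,1). \]
It is poised because a nonzero polynomial of degree less than~$t$ has no point of multiplicity~$t$.

\subsection{Compressing}

\begin{lemma}\label{lemma:compress}
Let $S'$ be obtained from $S$ by replacing each row by the row of the same length which starts at $a = 0$ and has no gaps. If $S'$ is poised, so is~$S$. In particular, a set is poised if its sequence of row lengths is.
\end{lemma}

\begin{proof}
Let row $b$ have length~$n_b$. The matrix of binomial coefficients $\binom{a}{j}$, with $a$ in that row and $0 \leq j < n_b$, is invertible by Vandermonde's formula. The span of the corresponding powers $x^a$ thus has a basis $(f_{b,j})_j$ with $f_{b,j}(1+z) = z^j + O(z^{n_b})$. The functions $\epsilon^{-j}f_{b,j}(1+\epsilon z)y^b$ are power series in~$\epsilon$ with constant terms $z^jy^b$. Their jet determinant with respect to $z\partial_z$ and $y\partial_y$ has constant term~$\pm D_{S'}$, so it is nonzero. By Lemma~\ref{lemma:chain}, it is a multiple of $D_S$ evaluated at the points $(1+\epsilon z_i, y_i)$.
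\end{proof}

\begin{cor}\label{cor:columns}
Let $\varphi : \ZZ^2 \to \ZZ$ be a surjective linear form. Let $N_h$ be the number of fibers of~$\varphi$ which contain more than $h$ points of~$S$. If $(N_0,N_1,\ldots)$ is poised, so is~$S$.
\end{cor}

\begin{proof}
We may assume that $\varphi(a,b) = a$. Compressing the columns yields a set whose $h$-th row has length~$N_h$. Apply Lemma~\ref{lemma:compress} to the rows of that set and then to the columns of~$S$.
\end{proof}

\begin{lemma}\label{lemma:onepoint}
Let $S$ have exactly $\tau$ points.
\begin{enumerate}
\item If the nonempty rows of $S$ have lengths $1,\ldots,t$ in some order, then $S$ is poised.
\item If $S$ is poised and $0 \leq j \leq t$, then any $j$ rows together contain at most $\tau - \tau_{t-j}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Corollary~\ref{cor:columns} with $\varphi(a,b) = b$; the resulting sequence is~$\kappa^1$. For (2), note that $D_S$ is a monomial times $\det(a^\alpha b^\beta)$. Hence every function on~$S$ is the restriction of a polynomial of degree less than~$t$. These polynomials form a space of dimension~$\tau$, and those which vanish on $j$ given horizontal lines form a subspace of dimension~$\tau_{t-j}$.
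\end{proof}

\subsection{Cutting}

\begin{lemma}\label{lemma:cut}
Let $S'$ and $S''$ be poised. Assume that a linear form $\omega : \RR^2 \to \RR$ is smaller at every point of~$S'$ than at every point of~$S''$. Then $S = S' \cup S''$ is poised.
\end{lemma}

\begin{proof}
Let $|S'| = n'\tau$. Laplace expansion gives
\[ D_S = \sum_{A \subseteq S,\ |A| = n'\tau} \pm D_A(p_1,\ldots,p_{n'}) \, D_{S \setminus A}(p_{n'+1},\ldots,p_n). \]
Give $x_i$ and $y_i$ the weights $\omega(1,0)$ and $\omega(0,1)$ for $i \leq n'$, and weight zero otherwise. The summand for $A$ is homogeneous of weight $\sum_{z \in A}\omega(z)$. The least of these weights occurs only for $A = S'$, and that summand is nonzero.
\end{proof}

Besides $\kappa^1$, we need two sequences which are twice as long. For $n \in \{2,3\}$, put
\[ \kappa^n_h = \lceil n(2t-h)/4 \rceil \qquad (0 \leq h \leq 2t). \]
By inspecting the possible fractional parts, we have for $0 \leq h \leq 2t$
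\begin{equation}\label{eq:kappa}
  \bigl|\kappa^2_h - \tfrac24(2t+\tfrac12-h)\bigr| \leq \tfrac14, \qquad
  \bigl|\kappa^3_h - \tfrac34(2t+\tfrac12-h)\bigr| \leq \tfrac38.
\end{equation}

\begin{lemma}\label{lemma:add}
Let $n \in \{1,2,3\}$. The sequence $\kappa^n$ has sum $n\tau$ and is poised. If $\ell$ is poised, so is $\ell + \kappa^n$.
\end{lemma}

\begin{proof}
The diagram $[\kappa^n]$ is cut out of $\NN^2$ by one linear inequality, namely $a+b < t$ for $n = 1$ and $4a + nb < 2nt$ otherwise. Its complement in $[\ell + \kappa^n]$ has row lengths~$\ell$. By Lemmas~\ref{lemma:compress} and~\ref{lemma:cut}, the second claim thus follows from the first. In particular, all multiples of $\kappa^1$ are poised.

For $n \in \{2,3\}$, we use Corollary~\ref{cor:columns} with $\varphi(a,b) = 2a+b$. On row $b = 2h + \iota$, where $\iota \in \{0,1\}$, this form takes the values $2j + \iota$ with $h \leq j < h + \kappa^n_b$. For fixed~$\iota$, these ranges of~$j$ are nested and shrink as $h$ grows, since $\kappa^n_{b+2} \leq \kappa^n_b - 1$ whenever $\kappa^n_b > 0$. Hence $N_h = \kappa^n_{2h} + \kappa^n_{2h+1} = n(t-h)$ for $0 \leq h < t$, and $N_h = 0$ for $h \geq t$. This is the sequence~$n\kappa^1$.
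\end{proof}

\section{Absorbing rounding errors}

The sequence $s\kappa^1$ is poised, but this property is fragile: for $t = 2$, the sequence $(6,3)$ is poised while $(5,3,1)$ is not, since the square of a parabola through three points is supported in its diagram. The next proposition shows that arbitrary small errors can be tolerated if they are balanced by one additional, incomplete row placed before the longest row.

\begin{prop}\label{prop:absorb}
Let $s \geq 1$, and let $\varepsilon_1,\ldots,\varepsilon_t$ be integers between $s/3$ and~$2s/3$. Then the sequence given by
\[ \ell_0 = st - \sum_{h=1}^t \varepsilon_h, \qquad \ell_h = s(t-h) + \varepsilon_h \quad (1 \leq h \leq t), \]
which has sum $s\tau$, is poised.
\end{prop}

\begin{proof}
Let $\varepsilon^*_1 \geq \cdots \geq \varepsilon^*_t$ be the numbers $\varepsilon_h$ in decreasing order. Put
\[ r = \varepsilon^*_t, \qquad n = s-r, \qquad \eta_h = \varepsilon^*_h - r. \]
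Then $0 \leq \eta_h \leq s/3 \leq \min\{r,n\}$ and $\eta_t = 0$. For $1 \leq i \leq n$, let $\nu_i$ be the number of indices $h$ with $\eta_h \geq i$. We let the first $n$ points use up row~$0$, and then show that what is left is poised for the other $r$ points.

\emph{One point.} Let $A \subset \NN^2$ be a poised set of $\tau$ points. Write $X(A)$ and $Y(A)$ for the sums of its first and second coordinates, so that $D_A$ is a nonzero multiple of $x^{X(A)}y^{Y(A)}$. Let row~$0$ of $A$ have length $t - \nu$; then $0 \leq \nu \leq t$ by Lemma~\ref{lemma:onepoint}(2). For $1 \leq j \leq t$, we apply that lemma to the rows $0,\ldots,j-1$ and to the rows $1,\ldots,j-1$. This shows that $A$ has at least
\[ \tau_{t-j} + (\nu - j + 1)_+ \]
points with second coordinate at least~$j$. Summing over~$j$ gives
\begin{equation}\label{eq:ybound}
  Y(A) \geq e + \tau_\nu, \qquad \text{where } e = \tau_0 + \cdots + \tau_{t-1}.
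\end{equation}
Equality holds if and only if the row lengths of $A$ are
\[ \pi^\nu_0 = t - \nu, \qquad
  \pi^\nu_h = t-h+1 \quad (1 \leq h \leq \nu), \qquad
  \pi^\nu_h = (t-h)_+ \quad (h > \nu). \]
Conversely, any set with row lengths $\pi^\nu$ is poised by Lemma~\ref{lemma:onepoint}(1).

\emph{The first $n$ points.} Let $S = [\ell]$. By Laplace expansion, $D_S$ is the sum of the terms
\[ \pm D_{A_1}(p_1) \cdots D_{A_n}(p_n) \, D_{S \setminus (A_1 \cup \cdots \cup A_n)}(p_{n+1},\ldots,p_s) \]
over all tuples of disjoint poised subsets $A_i \subseteq S$ of size~$\tau$. We have $\sum_i \nu_i = \sum_h \eta_h$, and $h \leq \nu_i$ if and only if $i \leq \eta_h$. Therefore
\[ \sum_i \pi^{\nu_i}_0 = \ell_0, \qquad
  \sum_i \pi^{\nu_i}_h = n(t-h) + \eta_h \leq \ell_h \quad (1 \leq h \leq t). \]
So there is a tuple $(B_1,\ldots,B_n)$ in which $B_i$ has row lengths $\pi^{\nu_i}$ and consists, in each row, of the leftmost points not used by $B_1,\ldots,B_{i-1}$.

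We claim that no other tuple contributes the same monomial in the variables of $p_1,\ldots,p_n$. Let $(A_i)_i$ be any tuple, and let row~$0$ of $A_i$ have length $t - \nu_i'$. Since the $B_i$ exhaust row~$0$, we have $\sum_i \nu_i' \geq \sum_i \nu_i$. By~\eqref{eq:ybound},
\begin{align*}
  \sum_i \frac{2(Y(A_i) - e)}{2\nu_i+1}
  &\geq \sum_i \frac{\nu_i'(\nu_i'+1)}{2\nu_i+1}
  = \sum_i \Bigl(\nu_i' + \frac{(\nu_i'-\nu_i)^2 - \nu_i^2}{2\nu_i+1}\Bigr) \\
  &\geq \sum_i \Bigl(\nu_i - \frac{\nu_i^2}{2\nu_i+1}\Bigr)
  = \sum_i \frac{2(Y(B_i) - e)}{2\nu_i+1}.
\end{align*}
If $Y(A_i) = Y(B_i)$ for all~$i$, equality holds throughout, and so $A_i$ has row lengths~$\pi^{\nu_i}$. If moreover $X(A_i) = X(B_i)$ for all~$i$, then $A_1 = B_1$ because $B_1$ is leftmost, then $A_2 = B_2$, and so on. This proves the claim.

\emph{The other $r$ points.} It remains to show that the complement
\[ S^* = \{ (a,h) \mid 1 \leq h \leq t,\ n(t-h) + \eta_h \leq a < s(t-h) + \varepsilon_h \} \]
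of the sets $B_i$ is poised. In the coordinate $j = a - s(t-h)$, it is given by
\[ \beta_h \leq j < \varepsilon_h, \qquad \text{where } \beta_h = \eta_h - r(t-h). \]
Since $\eta_h - \eta_{h+1} \leq r$, we have $\beta_1 \leq \cdots \leq \beta_t = 0$. Fix $h \in \{1,\ldots,t\}$. For $j \geq 0$, only the upper bound matters, and the line with coordinate $j$ contains at least $h$ points of~$S^*$ if and only if $j < \varepsilon^*_h$. For $j < 0$, only the lower bound matters, and the line contains at least $h$ points if and only if $\beta_h \leq j$. The number of lines with at least $h$ points is thus
\[ \varepsilon^*_h - \beta_h = r(t-h+1). \]
No line has more than $t$ points. So Corollary~\ref{cor:columns} reduces us to the poised sequence~$r\kappa^1$.
\end{proof}

An incomplete row arises naturally when a diagram of height about~$2t$ is cut in the middle.

\begin{prop}\label{prop:twolayers}
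Let $s \geq 1$. Let $\ell = (\ell_0,\ldots,\ell_{2t})$ have sum $4s\tau$, and assume that $\ell_h = s(2t-h) + \varepsilon_h$ with $s/3 \leq \varepsilon_h \leq 2s/3$ for all~$h$. Then $\ell$ is poised.
\end{prop}

\begin{proof}
By Lemma~\ref{lemma:add}, it suffices to treat $\ell' = \ell - 2s\kappa^1$. This sequence has sum $2s\tau$ and satisfies $\ell'_{t \pm h} = s(t-h) + \varepsilon_{t \pm h}$ for $0 \leq h \leq t$. Put $b_\pm = st - \sum_{h=1}^t \varepsilon_{t \pm h} \geq 0$. The rows of $[\ell']$ above row~$t$ contain $s\tau - b_+$ points, and those below contain $s\tau - b_-$ points. Hence $\ell'_t = b_- + b_+$.

Split $[\ell']$ into two parts: the lower rows together with the leftmost $b_-$ points of row~$t$, and the rest. Read outwards from row~$t$, both parts have row lengths as in Proposition~\ref{prop:absorb}, so both are poised by Lemma~\ref{lemma:compress}. They are separated by the linear form $b + \delta a$ for small $\delta > 0$, and Lemma~\ref{lemma:cut} applies.
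\end{proof}

\begin{cor}\label{cor:robust}
Let $m \geq 80$ be a nonsquare. Let $\ell = (\ell_0,\ldots,\ell_{2t})$ be a sequence of natural numbers with sum $m\tau$ such that
\[ \bigl|\ell_h - \tfrac{m}{4}(2t + \tfrac12 - h)\bigr| \leq \lceil \sqrt{m}/6 \rceil + \tfrac54 \qquad (0 \leq h \leq 2t). \]
Then $\ell$ is poised.
\end{cor}

\begin{proof}
Write $m = 4s + n$ with $n \in \{0,2,3,5\}$. Since $m \neq 81$, we have $s \geq 20$. According to the value of~$n$, subtract $0$, $\kappa^2$, $\kappa^3$ or $\kappa^2 + \kappa^3$ from~$\ell$. The result has sum $4s\tau$. By~\eqref{eq:kappa}, its entries are $s(2t-h) + \varepsilon_h$ with integers $\varepsilon_h$ satisfying
\[ |\varepsilon_h - s/2| < \lceil \sqrt{m}/6 \rceil + 2. \]
By Lemma~\ref{lemma:add} and Proposition~\ref{prop:twolayers}, it suffices to check that $|\varepsilon_h - s/2| \leq s/6$.

If $m \leq 144$, the displayed bound is~$4$. Then $|\varepsilon_h - s/2| \leq 7/2$, which is enough for $s \geq 21$. For $s = 20$ we even have $|\varepsilon_h - s/2| \leq 3$. If $m > 144$, then $m - 4\sqrt{m} - 77 > 0$, and so $\sqrt{m}/6 + 3 < (m-5)/24 \leq s/6$.
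\end{proof}

\section{Triangles of irrational slope}

The following sets will turn out to be the initial exponents of the forms of degree~$d$.

\begin{defn}
Let $d \geq 1$ and let $\lambda$ be irrational. Put $n_j = 3d - 9j$. The set $S_\lambda$ consists of the points $(a,j) \in \ZZ^2$ with
\[ 0 \leq j < d/3, \qquad -\lambda n_j < a < (1-\lambda)n_j, \]
together with the \emph{apex} $(0,d/3)$ in case that $3$ divides~$d$.
\end{defn}

For $j < d/3$, row $j$ has exactly $n_j$ points. Summing up, $|S_\lambda| = (d+1)(d+2)/2$. The lengths of the columns are only known approximately.

\begin{lemma}\label{lemma:count}
Let $\lambda > 1$ be irrational. Let $N_h$ be the number of columns of~$S_\lambda$ with more than $h$ points, and put
\[ H = \frac{2d+3}{6\lambda}, \qquad Q(h) = \frac{9\lambda^2}{2}(H-h)_+^2. \]
Then $|N_h - Q(h) + Q(h+1)| \leq \lceil\lambda\rceil + 9/8$ for all $h \geq 0$. If $3\lambda h \geq d$, then $N_h = 0$.
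\end{lemma}

\begin{proof}
Let $C(h)$ be the number of points $(a,j) \in S_\lambda$ such that $(a,j+h) \in S_\lambda$. By convexity, the columns have no gaps. A column of length $l$ thus contributes $(l-h)_+$ to~$C(h)$, and $N_h = C(h) - C(h+1)$. We disregard the apex for the moment.

For $j \geq 0$, write $\lceil -\lambda n_j \rceil = -\lambda n_j + \xi_j$ with $0 \leq \xi_j < 1$. Since $\lambda > 1$, both ends of row~$j$ move to the right as $j$ grows. If $n_{j+h} > 0$, the number of columns which meet both row $j$ and row $j+h$ is therefore the positive part of the integer
\[ \lceil -\lambda n_j \rceil + n_j - \lceil -\lambda n_{j+h} \rceil = (n_j - 9\lambda h) + \xi_j - \xi_{j+h}. \]
This integer differs from $n_j - 9\lambda h$ by less than~$1$. So it is nonnegative if $n_j > 9\lambda h$ and nonpositive otherwise. Also $n_j > 9\lambda h$ implies $n_{j+h} > 0$. Let $J_h = \lceil d/3 - \lambda h \rceil_+$ be the number of indices $j \geq 0$ with $n_j > 9\lambda h$. We obtain
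\[ C(h) = \sum_{j \geq 0} (3d - 9\lambda h - 9j)_+ + E(h), \qquad E(h) = \sum_{j < J_h} (\xi_j - \xi_{j+h}). \]

For any real number~$z$,
\[ 0 \leq \frac{(z + 9/2)_+^2}{18} - \sum_{j \geq 0}(z-9j)_+ \leq \frac98. \]
This is clear for $z \leq 0$. For $z > 0$, the difference equals $(z' - 9/2)^2/18$, where $z' \in (0,9]$ is the last positive summand. Taking $z = 3d - 9\lambda h$ gives
\begin{equation}\label{eq:count}
  Q(h) - \tfrac98 \leq C(h) - E(h) \leq Q(h).
\end{equation}
The apex, if present, is alone in its column, since all other points have $a < 0$. It only affects~$C(0)$. As $C(0) = |S_\lambda| = Q(0) - 1/8$ and $E(0) = 0$, the estimate~\eqref{eq:count} remains valid.

Finally, put $\Xi(i) = \sum_{j<i}(\xi_j - 1/2)$, so that
\[ E(h) = \Xi(J_h) + \Xi(h) - \Xi(J_h + h) \qquad\text{and}\qquad |\Xi(i) - \Xi(i')| \leq |i-i'|/2. \]
If $J_h = 0$, then $E(h) = E(h+1) = 0$. Otherwise $l = J_h - J_{h+1}$ lies between $1$ and~$\lceil\lambda\rceil$. On passing from $h$ to $h+1$, the three arguments of $\Xi$ change by $l$, $1$ and $l-1$, so $|E(h) - E(h+1)| \leq l$. Together with~\eqref{eq:count}, this proves the first claim. If $3\lambda h \geq d$, then $h \geq 1$ and $J_h = 0$, so $C(h) = 0$ and $N_h = 0$.
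\end{proof}

\begin{prop}\label{prop:window}
Let $m \geq 80$ be a nonsquare and put $\lambda_0 = \sqrt{m}/6$. For all but finitely many Pell pairs~$(d,t)$, the set $S_\lambda$ is poised for every irrational $\lambda$ with $|\lambda - \lambda_0| < d^{-3/2}$.
\end{prop}

\begin{proof}
Implied constants depend only on~$m$. As $\lambda_0$ is irrational and greater than~$1$, we have $\lambda > 1$ and $\lceil\lambda\rceil = \lceil\lambda_0\rceil$ for large~$d$. By~\eqref{eq:pell}, $(2d+3)/\sqrt{m} = 2t + 1 + O(d^{-1})$. In the notation of Lemma~\ref{lemma:count}, this gives
\[ H = 2t + 1 + O(d^{-1/2}), \qquad 9\lambda^2 = m/4 + O(d^{-3/2}). \]
Hence, uniformly for $0 \leq h \leq 2t$,
\[ Q(h) - Q(h+1) = 9\lambda^2(H - h - \tfrac12) + O(d^{-1}) = \tfrac{m}{4}(2t + \tfrac12 - h) + O(d^{-1/2}). \]
For $h \geq 2t+1$ we have $3\lambda h \geq 3\lambda H + O(d^{-1/2}) = d + 3/2 + O(d^{-1/2})$, so $N_h = 0$ for large~$d$. Finally $\sum_h N_h = |S_\lambda| = m\tau$. For large~$d$, the sequence $(N_h)_h$ thus satisfies the hypotheses of Corollary~\ref{cor:robust}, and Corollary~\ref{cor:columns} applies.
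\end{proof}

\part{Theta series}\label{part:theta}

\section{A family of valuations}

\subsection{Corners}
Let $K = \kk((q))$. Let $\OO_n$ be the set of formal sums of terms $q^cx^a$ with coefficients in~$\kk$, where $c \in \ZZ$ and $a \in \ZZ^n$, subject to the following condition: for every $w \in \RR^n$ and every bound, the number $c + w \cdot a$ is below that bound for only finitely many of the terms which occur. This is a $K$-algebra. It is stable under the derivations $x_i\partial_{x_i}$ and under the substitutions $x_i \mapsto qx_i$. For a multi-index~$a$, we write $|a|$ for the sum of its entries.

\begin{defn}
Let $\lambda \in \RR$. The \emph{weight} of a term $q^cx^ay^b$ is the pair $(|b|,\, c + \lambda|a|)$, and weights are ordered lexicographically. For a nonzero element $f \in \OO_n[y_1,\ldots,y_n]$, let $\ini_\lambda(f)$ be the sum of its terms of least weight, and let $\val_\lambda(f)$ be the second component of that weight.
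\end{defn}

The initial form $\ini_\lambda(f)$ is a nonzero Laurent polynomial and is multiplicative in~$f$. Hence $\OO_n[y_1,\ldots,y_n]$ is a domain, and $\val_\lambda$ extends to a homomorphism on the multiplicative group of its fraction field.

On a bounded interval, $\lambda \mapsto \val_\lambda(f)$ is the minimum of finitely many functions $c + \lambda|a|$. So it is concave and piecewise linear. The points at which its slope changes are the \emph{corners} of~$f$. At a corner~$\lambda$, we have $c + \lambda|a| = c' + \lambda|a'|$, where $|a|$ and $|a'|$ are the slopes on either side. Thus:
\begin{equation}\label{eq:corner}
  \parbox{0.8\textwidth}{Every corner is a rational number, and the slope drops there by a positive multiple of its denominator.}
\end{equation}
For irrational~$\lambda$, all terms of $\ini_\lambda(f)$ have the same degree~$|a|$. This degree is the slope at~$\lambda$, and we denote it by $\slope_\lambda(f)$. Multiplying $f$ by an element of $K^\times$ does not change it.

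\subsection{The cubic}
For $n \geq 1$, let $\Theta_n$ be the space of all $f \in \OO_1$ with $f(qx) = x^{-n}f(x)$, and let $\Theta_0 = K$. Then $\Theta_n\Theta_{n'} \subseteq \Theta_{n+n'}$. For $n \geq 1$ and $f = \sum_a c_ax^a$ with $c_a \in K$, the condition reads $c_{a+n} = q^ac_a$. Hence the series
\[ \theta_{n,a} = \sum_{l \in \ZZ} q^{la + nl(l-1)/2} x^{a+ln}, \]
where $a$ runs through any $n$ consecutive integers, form a $K$-basis of~$\Theta_n$, and $\theta_{n,a+n}$ is a $K$-multiple of~$\theta_{n,a}$. The value of $\val_\lambda$ on the $l$-th term exceeds its value on the zeroth term by $l(a + \lambda n) + nl(l-1)/2$. Therefore
\begin{equation}\label{eq:theta}
  \ini_\lambda(\theta_{n,a}) = x^a \qquad\text{if } -\lambda n < a < (1-\lambda)n.
\end{equation}
We abbreviate $\theta_i = \theta_{3,i}$ for $i = 0,1,2$. The next lemma is the classical parametrization of a plane cubic by theta functions.

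\begin{lemma}\label{lemma:cubic}
The graded homomorphism $K[X_0,X_1,X_2] \to \bigoplus_{n \geq 0}\Theta_{3n}$ with $X_i \mapsto \theta_i$ is surjective, and its kernel is generated by a cubic form~$G$. The two series
\[ \gamma = \frac{\partial G}{\partial X_0}(\theta_0,\theta_1,\theta_2), \qquad
  w = \theta_2 \cdot x\partial_x\theta_1 - \theta_1 \cdot x\partial_x\theta_2 \]
are nonzero.
\end{lemma}

\begin{proof}
For irrational $\lambda \in (0,1/3)$, we have $\ini_\lambda(\theta_i) = x^i$. Hence $\ini_\lambda(w) = -x^3$. Moreover, the monomials of a given degree in $\theta_1$ and $\theta_2$ have distinct slopes, so they are linearly independent over~$K$. The kernel is thus a homogeneous prime ideal of height at most one. It contains a cubic, since $\dim\Theta_9 = 9 < 10$. So it is generated by a form $G$ of degree at most three which involves~$X_0$.

Assume that the kernel contains a nonzero quadric. Sorting the exponents of $x$ by their residues modulo~$3$, we find that $\theta_i^2$ is a $K$-multiple of $\theta_j\theta_l$ for some ordering $(i,j,l)$ of $\{0,1,2\}$. But for irrational $\lambda$ between $-i/3$ and $(1-i)/3$, the slope of $\theta_i$ is~$i$ by~\eqref{eq:theta}, while the other two slopes are $i+1$ and $i+2$. This is a contradiction.

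Thus $G$ is a cubic, and the nonzero quadric $\partial G/\partial X_0$ is not in the kernel. In degree $n \geq 1$, the quotient by $G$ has dimension $3n = \dim\Theta_{3n}$, which proves surjectivity.
\end{proof}

\subsection{Expanding the determinant}
For a form $F$ over~$K$, put
\[ \Phi(F) = F(\theta_0 + y, \theta_1, \theta_2) \in \OO_1[y]. \]
Fix a Pell pair~$(d,t)$ for~$m$. Let $W \in \OO_m[y_1,\ldots,y_m]$ be the jet determinant, with respect to $x\partial_x$ and~$y\partial_y$, of the images under $\Phi$ of the monomials of degree~$d$.

\begin{prop}\label{prop:initial}
Let $\lambda$ be irrational and assume that $S_\lambda$ is poised. Then $W \neq 0$ and
\[ \slope_\lambda(W) = \sum_{(a,j) \in S_\lambda} \bigl(a + j \cdot \slope_\lambda(\gamma)\bigr). \]
\end{prop}

\begin{proof}
For $(a,j) \in S_\lambda$, choose a form $F_{a,j}$ of degree $d-3j$ with $F_{a,j}(\theta_0,\theta_1,\theta_2) = \theta_{n_j,a}$. For the apex, choose $F_{a,j} = 1$. By Lemma~\ref{lemma:cubic}, the forms $G^jF_{a,j}$ are a $K$-basis of the forms of degree~$d$. Computing $W$ with this basis only changes it by a factor in~$K^\times$.

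Put $\rho = \slope_\lambda(\gamma)$. As $\lambda$ is irrational, $\ini_\lambda(\gamma)$ is a single term. We have $\Phi(G) = y\gamma + O(y^2)$. By~\eqref{eq:theta}, the initial form of $\Phi(G^jF_{a,j})$ is therefore $x^{a+\rho j}y^j$, up to a factor in $\kk^\times q^{\ZZ}$. The derivations $x\partial_x$ and $y\partial_y$ multiply each term by an integer. So if we keep, in each column of the jet matrix, only the terms whose weight is that of the initial form, we obtain the matrix defining $D_{S'}$, up to scaling the columns. Here
\[ S' = \{ (a+\rho j, j) \mid (a,j) \in S_\lambda \}. \]
This set is a shear of~$S_\lambda$, hence poised. Thus $\ini_\lambda(W)$ equals $D_{S'}$ up to a factor in $\kk^\times q^{\ZZ}$, and the degree of $D_{S'}$ in the variables $x_i$ is the stated sum.
\end{proof}

To compare $W$ with the interpolation determinant, we use the affine coordinates $u = (\theta_0 + y)/\theta_2$ and $v = \theta_1/\theta_2$. Their Jacobian with respect to $x\partial_x$ and $y\partial_y$ is $-yw/\theta_2^3$. Lemma~\ref{lemma:chain} with $g = \theta_2^d$, applied at each of the $m$ points, yields
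\begin{equation}\label{eq:compare}
  W = \pm \prod_{i=1}^m \theta_2(x_i)^{d\tau - 3e} \bigl(y_i w(x_i)\bigr)^e \cdot \Delta_{d,t}(u_1,v_1,\ldots,u_m,v_m),
\end{equation}
where now $u_i = u(x_i,y_i)$ and $v_i = v(x_i)$.

\section{Factors of large degree}\label{sect:factors}

For a polynomial $f$ over $\kk$ of total degree~$D$ in $2m$ variables, put
\[ \tilde f = \prod_{i=1}^m \theta_2(x_i)^D \cdot f(u_1,v_1,\ldots,u_m,v_m) \in \OO_m[y_1,\ldots,y_m]. \]
The quasi-periodicity of theta series restricts where such an element can have corners.

\begin{lemma}\label{lemma:degree}
If $\tilde f$ is nonzero and has a corner with denominator~$b$, then $b \leq 3mD$.
\end{lemma}

\begin{proof}
For $\beta \in \NN^m$, the coefficient of $y^\beta$ in $\tilde f$ is a polynomial in the series $\theta_l(x_i)$ which is homogeneous of degree $D - \beta_i$ in the $i$-th triple. Substituting $qx_i$ for $x_i$ for all~$i$ multiplies this coefficient by $\prod_i x_i^{-3(D-\beta_i)}$. The same substitution turns $\val_\lambda$ into $\val_{\lambda+1}$. If $B$ is the least degree in $y_1,\ldots,y_m$ of a term of~$\tilde f$, we thus have
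\[ \val_{\lambda+1}(\tilde f) = \val_\lambda(\tilde f) - 3\lambda(mD - B). \]
So the slope decreases by $3(mD-B) \leq 3mD$ over any interval of length one with irrational endpoints. By concavity, this bounds the drop at each single corner. By~\eqref{eq:corner}, that drop is at least~$b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $\lambda_0 = \sqrt{m}/6$ is irrational, while corners are rational and discrete. Hence there is an open interval $I$ around~$\lambda_0$ which contains no corner of $\theta_2$, $w$ or~$\gamma$. It depends only on~$m$. Let $(d,t)$ be a Pell pair which is so large that Proposition~\ref{prop:window} applies and that the interval
\[ I_d = (\lambda_0 - d^{-3/2},\, \lambda_0 + d^{-3/2}) \]
is contained in~$I$. By Proposition~\ref{prop:initial}, $W \neq 0$. So $\Delta_{d,t} \neq 0$ by~\eqref{eq:compare}.

\emph{A rational number with large denominator.} Consider the convergents of the continued fraction of~$\lambda_0$. A convergent with denominator $b$ differs from $\lambda_0$ by less than~$b^{-2}$, and consecutive denominators are coprime. Since $\lambda_0$ is a quadratic irrational, the ratios of consecutive denominators are bounded by some constant~$M$. Of the last two denominators not exceeding~$d/3$, at least one is not divisible by~$3$. This gives a convergent $\mu$ whose denominator $b$ satisfies
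\[ 3 \nmid b, \qquad \frac{d}{3M^2} \leq b \leq \frac{d}{3}. \]
For large~$d$, we have $\mu \in I_d$. One of the numbers $b$, $2b$, $3b$ is congruent to $d$ modulo~$3$, and so equals $d - 3j_0$ for some $j_0$ with $0 \leq j_0 < d/3$. Then $\mu n_{j_0}$ is an integer.

\emph{A corner of~$W$.} For irrational $\lambda \in I_d$, Propositions~\ref{prop:window} and~\ref{prop:initial} show that
\[ \slope_\lambda(W) = \sum_{0 \leq j < d/3} n_j \lceil -\lambda n_j \rceil + \text{const}, \]
with a constant which does not depend on~$\lambda$. Indeed, row $j$ of $S_\lambda$ consists of $n_j$ consecutive integers starting at $\lceil -\lambda n_j \rceil$, and $\slope_\lambda(\gamma)$ is constant on~$I$. Every summand is nonincreasing in~$\lambda$, and the summand for $j_0$ drops at~$\mu$. Hence $\mu$ is a corner of~$W$.

\emph{The factor.} Write $\Delta_{d,t} = c_0 f_1 \cdots f_N$ with $c_0 \in \kk^\times$ and irreducible polynomials~$f_l$. By~\eqref{eq:compare}, all $\tilde f_l$ are nonzero, and
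\[ \val_\lambda(W) - \sum_l \val_\lambda(\tilde f_l) \]
is a fixed integer combination of $\val_\lambda(\theta_2)$ and $\val_\lambda(w)$. This difference has constant slope on~$I$. So $\mu$ is a corner of some~$\tilde f_l$. By Lemma~\ref{lemma:degree} and since $d \geq t$,
\[ \deg f_l \geq \frac{b}{3m} \geq \frac{t}{9mM^2}. \qedhere \]
\end{proof}

\begin{rem}
The theorem can also be read as a failure of generic flatness. Let $A = \kk[u_1,\ldots,v_m]$, and let $C_{d,t}$ be the cokernel of the matrix over~$A$ which defines~$\Delta_{d,t}$. Its fiber at a tuple of distinct points with ideal sheaf $\mathcal{I}$ is $H^1(\PP^2,\mathcal{I}^t(d))$. For large Pell pairs, $C_{d,t}$ is a torsion module whose support is the zero set of~$\Delta_{d,t}$. Hence the direct sum of these modules has infinitely many associated primes of height one, and it does not become flat after inverting any nonzero element of~$A$.
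\end{rem}

\begin{caveat}
The curves of degree~$d$ which appear on these hypersurfaces do not violate Nagata's inequality, since $d > t\sqrt{m}$ for large Pell pairs. Our result does not say whether that inequality holds on a dense open set of configurations.
\end{caveat}

\section{Outlook}\label{sect:outlook}

\subsection*{Fewer points}
The bound $m \geq 80$ is only used in Proposition~\ref{prop:window}. For $36 < m < 80$, our estimate of the rounding errors is too coarse. For $m < 36$ we have $\lambda_0 < 1$, so the count in Lemma~\ref{lemma:count} no longer applies. We expect Corollary~\ref{cor:main} to hold for all nonsquare $m \geq 10$.

\subsection*{Squares and higher dimensions}
If $m > 1$ is a square, the left hand side of~\eqref{eq:pell} factors and there are only finitely many Pell pairs. For $n \geq 3$, we likewise lack an infinite supply of square interpolation matrices. It is conceivable that the question of Ballico, Cid-Ruiz and Singh has an affirmative answer in such cases, in which case the answer would depend on the arithmetic of~$m$.

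\subsection*{Positive characteristic}
Lemmas~\ref{lemma:compress} and~\ref{lemma:onepoint} rely on Vandermonde determinants in the exponents, which can vanish modulo a prime. A treatment of fields such as $\overline{\mathbb{F}}_p$ would need a replacement for them.

\end{document}
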